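\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{CP}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\Ag}{\mathfrak A}
\newcommand{\cs}{\mathop{\#}\nolimits}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{\large\bf BRANCHED COVERINGS OF ARBITRARY\\ CLOSED ORIENTED 4-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

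\begin{abstract}\noindent
We prove that every $\pi_1$-surjective map of degree $d\geq4$ between closed connected oriented PL 4-manifolds is homotopic to a simple covering branched over a self-transversally immersed surface, which can be taken embedded if $d\geq5$. Both bounds are optimal. In particular, the symmetric square of a surface of genus $g\geq3$ is not a simple 4-fold covering of $S^4$ branched over an embedded locally flat surface, so the fifth sheet in the theorem of Iori and Piergallini is necessary. As applications, we determine which 4-manifolds are branched coverings of a given simply connected one, and which closed simply connected smooth 4-manifolds are quasiregularly elliptic.

\medskip\noindent
{\sl Keywords}\/: branched covering, 4-manifold, mapping degree, cubic resolvent.

\smallskip\noindent
{\sl AMS Classification}\/: 57M12 (primary), 57K40, 57K45 (secondary).
\end{abstract}

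\section{Introduction}

Piergallini \cite{Pi95} represented all closed oriented PL 4-manifolds as simple coverings of $S^4$ with four sheets, allowing the branch surface to have transversal double points, or \emph{nodes}. Iori and Piergallini \cite{IP02} removed the nodes at the price of a fifth sheet, and left open whether that sheet is needed. That four sheets suffice is recorded as a conjecture in \cite[Conjecture 2.7]{CK12}.

Other bases were considered by Piergallini and Zuddas \cite{PZ21}, who characterized the branched coverings of $\CP^2$, of the two $S^2$-bundles over $S^2$, of $S^3\times S^1$, and of certain connected sums of these. Their coverings have degree at most $4$ if nodes are allowed, and at most $5$, $6$ or $9$, according to the case, if they are not. Recently Bais, Piergallini and Zuddas \cite{BPZ26} treated every base $N$ having a handle decomposition without 1- and 3-handles. For $d\geq4$, they showed that $M$ is a $d$-fold branched covering of such an $N$ exactly when the intersection lattice of $N$, rescaled by $d$, embeds in that of $M$, and that maps $M\to N$ of degree $d$ are homotopic to branched coverings. Their bases are simply connected.

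In dimension three no restriction on the base is needed. By a theorem of Edmonds \cite{Ed79}, a map of degree at least $3$ between closed oriented 3-manifolds is homotopic to a branched covering if it is \emph{$\pi_1$-surjective}, that is, onto on fundamental groups. This suggests two questions: \emph{does the same hold in dimension four, and how many sheets does a non-singular branch surface require?}

We answer both. Manifolds are oriented and PL, and branched coverings preserve the orientation. Branch surfaces may be disconnected or non-orientable. We write $\beta_M$ for the intersection lattice of $M$, $b_2^\pm(M)$ for its indices and $\sigma(M)$ for its signature. Our main result is the following.

\begin{theorem}\label{main}
Let $f\colon M\to N$ be a $\pi_1$-surjective map of degree $d\geq4$ between closed connected oriented PL $4$-manifolds. Then $f$ is homotopic to a simple $d$-fold covering branched over a locally flat self-transversally immersed surface. If $d\geq5$, the surface can be taken embedded.
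\end{theorem}

For simply connected bases this removes the hypothesis on handles from \cite[Theorem A]{BPZ26}.

\begin{corollary}\label{sc}
Let $M$ and $N$ be closed connected oriented PL $4$-manifolds, with $N$ simply connected.
\begin{itemize}
\item[(a)] $M$ is a branched covering of $N$ if and only if $b_2^+(M)\geq b_2^+(N)$ and $b_2^-(M)\geq b_2^-(N)$.
\item[(b)] For $d\geq4$, there is a $d$-fold branched covering $M\to N$ if and only if $d\cdot\beta_N$ embeds isometrically in $\beta_M$. The covering can then be chosen as in Theorem \ref{main}.
\end{itemize}
\end{corollary}

The bound $4$ in Theorem \ref{main} is optimal, because a branched covering $T^4\to S^4$ has at least four sheets \cite{BE78}. Our second theorem says that the bound $5$ is optimal over every base, even if the homotopy class is left free. Let $P_g$ denote the symmetric square of a closed Riemann surface of genus $g$.

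\begin{theorem}\label{sharp}
Consider simple coverings of degree at most $4$ branched over locally flat self-transversally immersed surfaces.
\begin{itemize}
\item[(a)] For $g\geq3$, every such covering $P_g\to S^4$ has at least $2g-2$ nodes.
\item[(b)] For every closed connected oriented PL $4$-manifold $N$ and every $n\geq0$, there is a closed connected oriented PL $4$-manifold $M$ which has $\pi_1$-surjective maps to $N$ of degrees $4$ and $5$, and for which every such covering $M\to N$ has more than $n$ nodes.
\end{itemize}
\end{theorem}

\begin{remark}
Part (a) settles the question of \cite{IP02} and disproves the conjecture mentioned above (compare Problem 4.113 (A) in \cite{Ki97}). Part (b) gives a negative answer to the question that closes \cite{PZ21}, for each of the bases considered there.
\end{remark}

Heikkil\"a and Pankka \cite{HP25}, using \cite{PZ21}, classified the closed simply connected quasiregularly elliptic 4-manifolds up to homeomorphism. Taking $M=T^4$ in Corollary \ref{sc} shows that the smooth structure plays no role.

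\begin{corollary}\label{qr}
A closed simply connected oriented Riemannian $4$-manifold $N$ admits a non-constant quasiregular map from $\R^4$ if and only if $b_2^+(N)\leq3$ and $b_2^-(N)\leq3$.
\end{corollary}

To prove Theorem \ref{main}, we deform $f$ to a branched covering outside a 4-ball (Section \ref{handles}) and fill in the ball with at most one cusp and, for $d\geq5$, at most one node (Section \ref{ball}). A congruence then shows that these last singularities cannot occur. Theorem \ref{sharp} comes from comparing a 4-fold covering with its cubic resolvent (Section \ref{resolvent}). A non-existence statement in \cite{PS12}, which conflicts both with \cite{PZ21} and with Theorem \ref{main}, is discussed in Section \ref{final}.

\section{Preliminaries}

We follow the terminology of \cite{PZ21}. A $d$-fold \emph{branched covering} $p\colon M\to N$ of compact oriented manifolds is a non-degenerate orientation preserving PL map that is an ordinary $d$-fold covering away from a minimal codimension two subpolyhedron $B_p\subset N$, and is a product near the boundary. It is determined by $B_p$ and by the monodromy $\pi_1(N-B_p)\to\Sg_d$, and it is \emph{simple} if meridians go to transpositions. If $p$ is simple, $M$ is connected and $N$ is a ball, then the monodromy is onto, since its image is transitive and generated by transpositions. We pass to the smooth category, which is equivalent to the PL one in our dimensions, when we use transversality or the $G$-signature theorem.

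In dimension four, a point of $B_p$ is a \emph{node} or a \emph{cusp} if $B_p$ is locally the cone on a Hopf link or on a trefoil knot, respectively. A cusp has a sign, given by the handedness of the trefoil. Let $p$ be simple. The meridians near such a point cannot all have the same monodromy, or $M$ would contain a point with link $RP^3$ or $\pm L(3,1)$. Hence, up to conjugation, the two standard meridians go to $(1\,2),(3\,4)$ at a node and to $(1\,2),(2\,3)$ at a cusp. In both cases the preimage of a cone neighborhood consists of $d-2$ balls. Their degrees are $2,2,1,\dots,1$ at a node and $3,1,\dots,1$ at a cusp.

\begin{definition}
A simple branched covering $p$ of 4-manifolds is \emph{admissible} if $B_p$ is a proper locally flat surface except at finitely many interior nodes and cusps. It is \emph{nodal} if moreover there are no cusps, and \emph{non-singular} if there are neither cusps nor nodes. We denote by $n(p)$ the number of nodes and by $c(p)$ the sum of the signs of the cusps.
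\end{definition}

The \emph{Galois closure} of $p$ is the branched covering $X\to N$ that completes the principal $\Sg_d$-bundle of orderings of the fibers over $N-B_p$. It may be disconnected. The group $\Sg_d$ acts on $X$, with the local monodromy groups as stabilizers. We have $X/\Sg_d=N$ and $X/\Sg_{d-1}=M$.

We will use three known theorems on branched coverings. The first is elementary for $k=2$, and is due to Berstein and Edmonds for $k=3$ \cite[Section 6]{BE79}.

\begin{theorem}\label{BE}
Let $F$ be a compact connected oriented $k$-manifold, $k=2,3$, whose boundary is non-empty, and connected if $k=3$. Every simple branched covering $\partial F\to S^{k-1}$ of degree $d\geq3$ (an ordinary covering if $k=2$) extends to a simple $d$-fold covering $F\to B^k$ branched over a proper submanifold.
\end{theorem}

Consider now a simple covering of $S^3$ branched over a link. It is \emph{ribbon fillable} if it bounds a simple covering of $B^4$ branched over a ribbon surface. A \emph{Montesinos move} takes place in a 3-ball that meets the link in two parallel unknotted arcs with distinct monodromies. It inserts, in either direction, two half twists if the monodromies commute and three half twists if they do not. The next result is due to Bobtcheva and Piergallini; see Theorem 3 of \cite{BP} and the paragraph following it.

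\begin{theorem}\label{BP}
Every connected simple covering of $S^3$ of degree $d\geq4$ branched over a link can be made ribbon fillable by isotopy and Montesinos moves.
\end{theorem}

The last one is a case of the extension theorem of Piergallini and Zuddas \cite{PZ19}, restated in \cite[Section 2]{PZ21}.

\begin{theorem}\label{PZ}
Let $W$ be a compact connected oriented $4$-manifold with non-empty connected boundary. Every ribbon fillable covering $\partial W\to S^3$ of degree $d\geq4$ extends to a nodal $d$-fold covering $W\to B^4$.
\end{theorem}

\section{Branched coverings of the 4-ball}\label{ball}

In this section we drop the fillability assumption from Theorem \ref{PZ}. For boundary coverings that are null-cobordant, compare \cite[Theorem 4.2]{BPZ26}.

\begin{proposition}\label{ext}
Let $W$ be a compact connected oriented $4$-manifold with non-empty connected boundary. Every simple covering $\partial W\to S^3$ of degree $d\geq4$ branched over a link extends to an admissible covering $W\to B^4$ with at most one cusp and, if $d\geq5$, at most one node.
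\end{proposition}

The proof needs four lemmas. The first two are known in substance (see \cite{Pi95,BP}).

\begin{lemma}\label{trace}
If $p'$ is obtained from $p\colon Y\to S^3$ by a Montesinos move, there is an admissible covering $Y\times[0,1]\to S^3\times[0,1]$ equal to $p$ over $0$ and equivalent to $p'$ over $1$. It has exactly one singular point. For two half twists this is a node, and for three it is a cusp whose sign is determined by the direction of twisting.
\end{lemma}

\begin{proof}
Let $D$ be the 3-ball of the move. Use $p$ over $0$, $p'$ over $1$, and the product covering outside $D\times[0,1]$. The branch set in $\partial(D\times[0,1])$ is a Hopf link or a trefoil, and we extend by coning. The components of $p^{-1}(D)$ are $d-2$ balls. Each corresponds to a 4-ball over $D\times[0,1]$, whose boundary is made of that 3-ball, a cylinder $S^2\times[0,1]$ and a second 3-ball. The product structure extends over these 4-balls by the Alexander trick.
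\end{proof}

\begin{lemma}\label{three}
Let $q\colon W\to B^4$ be admissible of degree $d\geq3$, with $W$ connected. Without changing $W$ or $q_{|\partial W}$, one can add to the singularities of $q$ three cusps, all of the same prescribed sign.
\end{lemma}

\begin{proof}
Label four strands by $(1\,2),(1\,2),(2\,3),(2\,3)$, and let $s_1,s_2$ be the first two braid generators. Both $s_1$ and $s_2^3$ preserve the labelling, so the plat closure $L(w)$ of any word $w$ in them defines a connected simple 3-fold covering of $S^3$. The link $L(s_1^3)$ is trivial with two components. Three Montesinos moves in the same direction turn it into $L((s_1s_2^3)^3)$.

The latter link is trivial too. Indeed, $s_1s_2^3$ is conjugate to $s_2s_1s_2^2=(s_1s_2)^2$, whose cube is central in the 3-strand braid group. Thus
$$(s_1s_2^3)^3=(s_1s_2)^6=\big((s_2s_1^2s_2)\,s_1^2\big)^2,$$
and both $s_1$ and $s_2s_1^2s_2$ are absorbed by the cap joining the first two strands.

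Stack the three cobordisms of Lemma \ref{trace} and close one end with the covering $B^4\to B^4$ branched over two trivial discs. We obtain a 3-fold covering $q_0\colon B^4\to B^4$ whose only singularities are three cusps of one sign. Its boundary is branched over the trivial link labelled $(1\,2),(2\,3)$. The mirror image has cusps of the other sign.

Since the monodromy of $q$ is onto, we can join small balls around two non-singular points of $B_q$ to form a 4-ball that meets $B_q$ in two trivial discs labelled $(1\,2),(2\,3)$. Over this ball, replace the 3-fold component of $q$ by $q_0$. Upstairs, a 4-ball is replaced by a 4-ball.
\end{proof}

By surgery along a 3-sphere in a 4-manifold we mean cutting along it and capping off with two balls.

\begin{lemma}\label{surgery}
In the interior of an oriented $4$-manifold, let $\gamma_1,\dots,\gamma_d$ be disjoint embedded loops and $S_1,\dots,S_d$ disjoint locally flat $3$-spheres. Suppose that $S_i$ meets $\gamma_i$ transversally in one point and misses $\gamma_j$ for $j>i$. Then surgery along all the loops, with any framings, and surgery along all the spheres give manifolds that are PL homeomorphic relative to the boundary.
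\end{lemma}

\begin{proof}
A thin regular neighborhood of $\gamma_1\cup S_1$ is a punctured $S^1\times S^3$ that misses the other loops. Surgery along $\gamma_1$, with either framing, turns it into a 4-ball, and so does surgery along $S_1$. We may therefore replace the former surgery by the latter. The other loops and spheres survive the surgery along $S_1$, and induction applies.
\end{proof}

Cusps and nodes were eliminated from coverings of $S^4$ in \cite{Pi95} and \cite{IP02}, with the help of a fourth and a fifth sheet. The next lemma uses the same idea of a spare sheet, in a form that treats both singularities at once and applies to any connected covering.

\begin{lemma}\label{cancel}
Let $q\colon W\to B^4$ be admissible of degree $d$, with $W$ connected. Let $x,y$ be two cusps of opposite signs, with $d\geq4$, or two nodes, with $d\geq5$. Then there is an admissible covering $W\to B^4$ that agrees with $q$ on $\partial W$ and has the singularities of $q$ except for $x$ and $y$.
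\end{lemma}

\begin{proof}
Remove open cone neighborhoods of $x$ and $y$, together with their preimages. There is an orientation reversing homeomorphism between the two new boundary spheres that matches the branch links. It lifts to the coverings, because the local monodromy is unique up to conjugation. Gluing by these maps gives an admissible covering of $V=B^4\cs(S^1\times S^3)$. Let $S\subset V$ be the gluing sphere. Its preimage consists of $d-2$ spheres, and surgery along them gives back $W$.

Take a short arc $\delta$ that misses the branch set and crosses $S$ once. Number its lifts $\delta_1,\dots,\delta_d$ as follows. For cusps, $\delta_1,\delta_2,\delta_3$ cross the sphere of degree $3$ over $S$. For nodes, $\delta_1,\delta_2$ cross one sphere of degree $2$ and $\delta_3,\delta_4$ cross the other. By the assumption on $d$, the lift $\delta_d$ crosses a sphere $S^*$ of degree $1$.

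Prolong $\delta$ until it enters a small 4-ball $E'$ disjoint from $S$ and from the branch set. Add to the branch set the boundary of a standard 3-ball $\Delta'\subset\Int E'$, with the monodromy that exchanges the sheets containing the ends of $\delta_1$ and $\delta_d$. This replaces two 4-balls over $E'$ by $S^3\times[0,1]$. The middle sphere $S'$ of this cylinder is the double of $\Delta'$, and surgery along it undoes the change. Let $\delta$ cross $\Delta'$ once and leave $E'$. Then $\delta_1$ and $\delta_d$ cross $S'$ once, and the other lifts miss it. Repeat this in a second ball $E''$, with $\delta_3$ in place of $\delta_1$, to obtain a sphere $S''$.

Now close up $\delta$ to an embedded loop $\gamma$ by an arc in the complement of $S$, $E'$, $E''$ and the branch set. This complement is connected and its monodromy group is still $\Sg_d$. So we can choose the arc in such a way that $\gamma$ has trivial monodromy. The preimage of $\gamma$ then consists of $d$ disjoint loops $\gamma_i\supset\delta_i$.

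Perform surgery on $V$ along $\gamma$, and extend the covering trivially over the new $B^2\times S^2$. By Lemma \ref{surgery} the base becomes $B^4$ again. The total space is surgered along $\gamma_1,\dots,\gamma_d$. Pair these loops with spheres, beginning with
$$(\gamma_d,S^*),\qquad(\gamma_1,S'),\qquad(\gamma_3,S'').$$
Each of the remaining $d-3$ spheres over $S$ meets exactly one of the remaining $d-3$ loops, in one point, and this completes the pairing. In this order the pairs satisfy the hypothesis of Lemma \ref{surgery}. Hence the new total space is homeomorphic, relative to the boundary, to the result of surgery along $S'$, $S''$ and all the spheres over $S$. That manifold is $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
By Theorem \ref{BP} and Lemma \ref{trace}, the given covering extends admissibly over a collar of $\partial W$ so as to be ribbon fillable on the inner boundary. Theorem \ref{PZ} extends it to an admissible covering $q\colon W\to B^4$. By Lemma \ref{three} we may assume $|c(q)|\leq1$. Now apply Lemma \ref{cancel} as many times as possible.
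\end{proof}

Over a closed base, the singularities satisfy congruences of a kind familiar from generic projections of algebraic surfaces.

\begin{lemma}\label{count}
If $p\colon M\to N$ is an admissible covering of closed oriented $4$-manifolds, then $n(p)$ is even and $c(p)$ is divisible by $3$.
\end{lemma}

\begin{proof}
Remove from $N$ open cone neighborhoods of the singular points, and let $X_0$ be the part of the Galois closure lying over the rest. Each non-trivial stabilizer in $X_0$ is generated by a transposition, so the alternating group $\Ag_d$ acts freely. The compact oriented 4-manifold $X_0/\Ag_d$ thus comes with a map to $B\Ag_d$, and hence to $B\Sg_d$.

Its boundary components are the double coverings of $S^3$ branched over the links of the singular points. There is one $RP^3$ for each node and one $\pm L(3,1)$ for each cusp. Their fundamental groups map isomorphically onto the even parts of the local monodromy groups, which are conjugate to $\langle(1\,2)(3\,4)\rangle$ and $\langle(1\,2\,3)\rangle$. Cusps of opposite signs give the same map on oppositely oriented manifolds. Therefore
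$$n(p)\,\alpha_2+c(p)\,\alpha_3=0\quad\text{in }H_3(\Sg_d;\Z),$$
where $\alpha_k$ is the image of a generator of $H_3(\Z/k;\Z)\cong\Z/k$ under the inclusion of the corresponding subgroup. (A term is absent if $d$ is too small for that subgroup to exist.)

It remains to see that $\alpha_k\neq0$. On the two subgroups, the permutation representation $\mathbb C^d$ has total Chern class $(1+t)^2$ and $(1+t)(1-t)$ respectively, where $t$ generates $H^2(\Z/k;\Z)$. So its second Chern class restricts to a generator of $H^4(\Z/k;\Z)$. By the natural isomorphism $H^4(G;\Z)\cong\Hom(H_3(G;\Z),\mathbb Q/\Z)$ for finite groups $G$, this class is non-zero on $\alpha_k$.
\end{proof}

\section{Branched coverings over the complement of a ball}\label{handles}

We now deform a map one handle at a time, as Edmonds \cite{Ed79} does in dimension three. The tools are Hopf's cancellation of preimages \cite{Ho30} and Stallings' binding ties and folds \cite{St65,St83}. Throughout this section we work smoothly and round corners without comment. We first recall the standard tubing argument.

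\begin{lemma}\label{tube}
Let $f\colon U\to V$ be a map of oriented $4$-manifolds without boundary, transversal to a properly embedded submanifold $D\cong\R^k$, $0\leq k\leq3$, with tubular neighborhood $D\times\R^{4-k}$. Let $\rho\subset\R^{4-k}$ be a ray from the origin, and let $\alpha\subset U$ be an embedded arc meeting $F=f^{-1}(D)$ exactly in its end points. Assume that:
\begin{itemize}
\item[(i)] near its ends, $f\circ\alpha$ runs with non-zero speed along rays $\{\mathrm{pt}\}\times\rho$;
\item[(ii)] the remaining part of $f\circ\alpha$ is homotopic in $V-D$, with fixed ends, into $D\times\rho$;
\item[(iii)] if $k=0$, the end points of $\alpha$ have opposite signs.
\end{itemize}
Then a homotopy supported near $\alpha$ changes $f$ into a map transversal to $D$, for which the preimage of $D$ is $F$ with a tube added along $\alpha$. For $k=0$ this means that the two end points are deleted.
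\end{lemma}

\begin{proof}
Let $\rho$ be the positive first axis. By (ii) and homotopy extension, we can arrange $f(\alpha)\subset D\times\rho$ without changing $F$. Near $\alpha$, let $h$ be the $\R^{4-k}$-component of $f$. We will modify only $h$.

Choose coordinates $(t,y,z)\in\R\times\R^k\times\R^{3-k}$ around $\alpha=[-1,1]\times\{0\}\times\{0\}$ such that, near the end points, $h$ equals
$$h_0(t,y,z)=(1-t^2+|y|^2,\,z).$$
Such coordinates exist near each end point by (i) and transversality. They extend along $\alpha$ if they induce the same orientation on $U$. For $k>0$ this is achieved by a reflection in $y$ at one end, and for $k=0$ it is (iii). The first components of $h$ and $h_0$ are both positive on $\Int\alpha$. So a linear interpolation makes $h=h_0$ near all of $\alpha$ without changing the zero set.

Near $\alpha$, the manifold $F$ now bounds the region $t^2\geq1+|y|^2$ in $\{z=0\}$. Enlarge this region by a thin 1-handle along $\alpha$. Write the result as $\{\lambda\leq0\}$, where $\lambda(t,y)$ has $0$ as a regular value and equals $1-t^2+|y|^2$ outside a small neighborhood of $\alpha$. Replace the first component of $h$ by $\lambda$ for $z$ near $0$, cutting off the change in the $z$-direction. The new zero set is the required one.
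\end{proof}

\begin{proposition}\label{skeleton}
Let $f\colon M\to N$ be a $\pi_1$-surjective map of degree $d\geq3$ between closed connected oriented $4$-manifolds. After a homotopy of $f$, there is a $4$-ball $E\subset N$ such that $f$ is a non-singular $d$-fold covering over $\Cl(N-E)$, and $f^{-1}(E)$ is a connected $4$-manifold with connected boundary $f^{-1}(\partial E)$.
\end{proposition}

\begin{proof}
Choose a handle decomposition of $N$, ordered by index, with one 0-handle, one 4-handle, and at least one handle of each of the indices $2$ and $3$. The union of the 3- and 4-handles is a regular neighborhood of a wedge of circles $R$, with one circle dual to each 3-handle. Since $f$ is $\pi_1$-surjective, after a homotopy it maps an embedded wedge of circles $G\subset M$ homeomorphically onto $R$. All later homotopies will be fixed on $G$. In particular, the arcs used in Lemma \ref{tube} will miss $G$, by general position.

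\smallskip
\emph{Handles of index at most $2$.} Let $K$ be the union of the handles already treated, initially empty, and put $V=\Cl(N-K)$. Assume inductively that $f$ is a non-singular $d$-fold covering over $K$, and that $U=f^{-1}(V)$ is a connected manifold with boundary $f^{-1}(\partial V)$.

Let $D\subset V$ be the core of the next handle, of index $k\leq2$. We may assume that $\partial D$ misses the branch link in $\partial K$ and that $f$ is transversal to $D$. Then $F=f^{-1}(D)$ has codimension at least two, so $U-F$ is connected. Up to homotopy, $V-D$ is obtained from $R$ by attaching cells of dimension at least two. Hence $\pi_1(U-F)\to\pi_1(V-D)$ is onto, since it is already onto on loops in $G$. It follows that any two interior points of $F$ are joined by an arc satisfying (i) and (ii) of Lemma \ref{tube}: start with an arc satisfying (i) and correct it by a loop in $U-F$.

If $k=0$, we cancel points of opposite signs until $F$ consists of $d$ positive points. If $k=1$, the oriented 1-manifold $F$ has $d$ initial points over one end of $D$ and $d$ terminal points over the other. So it consists of $d$ arcs running from one end to the other, and of some circles, which we tube to the arcs. If $k=2$, we tube the components of $F$ together. In each case $f_{|\partial F}$ now extends to a simple $d$-fold branched covering $g\colon F\to D$. For $k=2$ this is Theorem \ref{BE}.

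Take the handle $D\times B^{4-k}$ thin. Its preimage is then $F\times B^{4-k}$, where $f$ preserves the second coordinate and equals $f_{|\partial F}\times\id$ over the attaching region. As $D$ is convex, we can deform $f$ to $g\times\id$ there. The homotopy moves only the $D$-coordinate, is fixed over $K$, and is supported in a slightly thicker product. The new $U$ is the complement of a tubular neighborhood of $F$, so it is connected, and the induction continues.

\smallskip
\emph{Handles of index $3$.} Now $V$ is a regular neighborhood of $R$. Let $D_1,\dots,D_m\subset V$ be the cores of the 3-handles. The connected manifold $\partial V$ contains a ball $B^2\times[0,1]$ whose level discs are parallel to the core of the last 2-handle, and so have connected preimages. A thin neighborhood of an arc crossing all the spheres $\partial D_i$ can be moved onto this ball by an ambient isotopy of $\partial V$. We may thus assume that each $\partial D_i$ contains a level disc, and also that it is transversal to the branch link. Then $f^{-1}(\partial D_i)$ is connected.

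Make $f$ transversal to the cores, and put $F_i=f^{-1}(D_i)$ and $F=\bigcup_iF_i$. The two sides of $D_i$ determine two sides of each component of $F_i$. Suppose that a component $C$ of $U-F$ is adjacent to two distinct components of some $F_i$ from the same side. Join these by an arc through $C$. Since $V-\bigcup_jD_j$ is contractible, Lemma \ref{tube} applies in the complement of the other cores and of their preimages. It reduces the number of components of $F$ by one. After finitely many steps, no such configuration is left.

Let $C_0$ be the component of $U-F$ containing the vertex of $G$. The $i$-th circle of $G$ crosses $F$ exactly once, at a component $F_i'$ of $F_i$. Thus $C_0$ is adjacent to $F_i'$ from both sides, and therefore to no other component of $F_i$. So $C_0\cup F_1'\cup\dots\cup F_m'$ is open and closed in the connected manifold $U$. We conclude that $U-F$ and all the $F_i$ are connected.

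By Theorem \ref{BE}, each $f_{|\partial F_i}$ extends to a simple $d$-fold covering $g_i\colon F_i\to D_i$. Choose thin handles $D_i\times B^1$ whose attaching regions meet the branch link in segments $\{\mathrm{pt}\}\times B^1$, and deform $f$ to $g_i\times\id$ over them as before. What remains of $V$ is a 4-ball $E$. Its preimage is a deformation retract of $U-F$, hence connected. Finally, $f^{-1}(\partial E)$ is connected because $\partial E$ contains a parallel copy of $D_1$, over which the covering is connected.
\end{proof}

\section{The cubic resolvent of a 4-fold covering}\label{resolvent}

Let $p\colon M\to N$ be a nodal 4-fold covering of closed oriented 4-manifolds, with $N$ connected and $M$ possibly disconnected. Its Galois closure $X$ is a closed oriented manifold, the local model over a node being $(z,w)\mapsto(z^2,w^2)$. Up to conjugation, the possible stabilizers of the $\Sg_4$-action are
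\begin{equation}\label{stab}
1,\qquad\langle(1\,2)\rangle,\qquad\langle(1\,2),(3\,4)\rangle,
\end{equation}
and the last occurs exactly over the nodes.

Let $H\subset\Sg_4$ be the dihedral group of order $8$ preserving the partition $\{\{1,2\},\{3,4\}\}$. The \emph{cubic resolvent} of $p$ is $Y=X/H$. It is a 3-fold branched covering of $N$, with one singular point over each node. We identify the real cohomology of a quotient of $X$ with the invariant part of $H^*(X;\R)$. In particular $H^2(Y;\R)$ has a non-degenerate intersection form, which is $1/8$ of the restriction of that of $X$.

For $a\in H^*(M;\R)$, let $a_1,\dots,a_4$ be its pullbacks under the four projections $X\to M$, and let $\tau(a)=a_1+\dots+a_4\in H^*(N;\R)$ be its transfer. We denote cup products by juxtaposition, intersection numbers by a dot, and Betti numbers over $\F_2$ by $h_i$.

The use of transfers and cup products in the Galois closure goes back to Berstein and Edmonds \cite{BE78}. For Riemann surfaces, the relation between $M$ and $Y$ is the trigonal construction of Recillas \cite{Re74}.

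\begin{proposition}\label{res}
With this notation, the following hold.
\begin{itemize}
\item[(a)] $\sigma(Y)=\sigma(M)-\sigma(N)$.
\item[(b)] $b_2(Y)\leq h_2(M)+h_1(N)+h_2(N)+h_3(N)+\max(n(p)-1,0)$.
\item[(c)] Let $A$ be the kernel of $\tau$ on $H^1(M;\R)$. There is a linear map $\varphi\colon\Lambda^2A\to H^2(Y;\R)$ such that, for all $a,b,c,e\in A$,
\begin{align*}
\varphi(a\wedge b)\cdot\varphi(c\wedge e)={}&-2\,(ab)\cdot(ce)\\
&+\tfrac12\big(\tau(ab)\cdot\tau(ce)-\tau(ac)\cdot\tau(be)+\tau(ae)\cdot\tau(bc)\big).
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
(a). The signature of the quotient of $X$ by a subgroup is the average of the equivariant signatures $\sigma(g,X)$ over that subgroup. By \eqref{stab}, elements of order $3$ or $4$ have no fixed points, and double transpositions have only isolated ones. The $G$-signature theorem \cite{AS68} gives $\sigma(g,X)=0$ for all of these. If $s$ is the common value on the transpositions, then
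$$\sigma(N)=\frac{\sigma(X)+6s}{24},\qquad\sigma(Y)=\frac{\sigma(X)+2s}{8},\qquad\sigma(M)=\frac{\sigma(X)+3s}{6},$$
and (a) follows.

(b). Triangulate $N$ with $B_p$ as a subcomplex, and lift the triangulation to $X$. For an $\F_2[\Sg_4]$-module $L$, put $C(L)=\Hom_{\Sg_4}(C_*(X;\F_2),L)$. As a vector space, this complex has one summand $L^I$ for each simplex of $N$, where $I$ is the stabilizer of a chosen lift. For the permutation modules $\F_2$, $\F_2^4$ and $\F_2[\Sg_4/H]$, it computes the mod $2$ cohomology of $N$, $M$ and $Y$ respectively.

Let $K\subset\F_2^4$ be the kernel of the sum of the coordinates, and let $Q=K/\langle(1,1,1,1)\rangle$. The three non-zero elements of $Q$ correspond to the three partitions of $\{1,2,3,4\}$ into pairs, so $\F_2[\Sg_4/H]\cong\F_2\oplus Q$. Hence
$$b_2(Y)\leq h_2(Y)=h_2(N)+\dim H^2(C(Q)).$$

For both non-trivial groups $I$ in \eqref{stab}, the space $Q^I$ is spanned by the class of $(1,1,0,0)\in K^I$. So $K^I\to Q^I$ is always onto. The sum of the coordinates $(\F_2^4)^I\to\F_2$ is onto for the first two groups in \eqref{stab} and zero for the third. Writing $Z$ for the set of nodes, we obtain exact sequences of complexes
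$$0\to C^*(N;\F_2)\to C(K)\to C(Q)\to0,$$
$$0\to C(K)\to C^*(M;\F_2)\to C^*(N,Z;\F_2)\to0.$$
They give
$$\dim H^2(C(Q))\leq h_3(N)+\dim H^2(C(K))\leq h_3(N)+h_2(M)+h_1(N,Z).$$
Since $h_1(N,Z)=h_1(N)+\max(n(p)-1,0)$, this proves (b).

(c). For $a\in A$ we have $a_3+a_4=-(a_1+a_2)$. Therefore
$$\varphi(a\wedge b)=(a_1+a_2)(b_1+b_2)$$
is $H$-invariant. Put $w_{ij}=(a_i+a_j)(b_i+b_j)(c_i+c_j)(e_i+e_j)$ and expand the sum of the $w_{ij}$ over all $16$ ordered pairs. The monomials in which $i$ or $j$ occurs exactly once sum to zero, as $\tau$ vanishes on $A$. The others give
$$\sum_{i,j}w_{ij}=8\,\tau(abce)+2\,\Pi,\qquad\Pi=\tau(ab)\tau(ce)-\tau(ac)\tau(be)+\tau(ae)\tau(bc).$$
Since $\sum_iw_{ii}=16\,\tau(abce)$, we get
$$\sum_{i<j}w_{ij}=-4\,\tau(abce)+\Pi.$$
Evaluate on $[X]$. The six terms on the left are permuted by $\Sg_4$, so each gives $8\,\varphi(a\wedge b)\cdot\varphi(c\wedge e)$. The right side gives $-96\,\langle abce,[M]\rangle+24\,\langle\Pi,[N]\rangle$. Dividing by $48$ yields (c).
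\end{proof}

\section{The proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Deform $f$ as in Proposition \ref{skeleton}, and put $W=f^{-1}(E)$. By Proposition \ref{ext}, the covering $f_{|\partial W}$ has an admissible extension $q\colon W\to E$ with at most one cusp and, if $d\geq5$, at most one node. As $E$ is a ball, $q$ is homotopic to $f_{|W}$ relative to $\partial W$. Replacing $f_{|W}$ by $q$ gives an admissible covering $p\colon M\to N$ homotopic to $f$, whose singularities are those of $q$. By Lemma \ref{count}, $p$ can have neither exactly one cusp nor exactly one node. So it is nodal, and it is non-singular if $d\geq5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sc}]
Duan and Wang \cite{DW} proved that, for $N$ simply connected and $d>0$, a map $M\to N$ of degree $d$ exists if and only if $d\cdot\beta_N$ embeds isometrically in $\beta_M$. Together with Theorem \ref{main} this gives (b), and the necessity of the inequalities in (a).

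For their sufficiency (compare \cite[Proposition 3.2]{BPZ26}), recall that every unimodular lattice is rationally equivalent to a diagonal one with entries $\pm1$. The inequalities therefore give an isometric embedding $\beta_N\otimes\mathbb Q\to\beta_M\otimes\mathbb Q$. Clearing denominators, we embed $k^2\cdot\beta_N$ in $\beta_M$ for some $k\geq2$, and (b) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qr}]
If $b_2^\pm(N)\leq3=b_2^\pm(T^4)$, Corollary \ref{sc} gives a branched covering $T^4\to N$ that is PL for smooth triangulations, and hence quasiregular. Compose it with $\R^4\to T^4$. Conversely, if there is a non-constant quasiregular map $\R^4\to N$, then $H^*(N;\R)$ embeds in $\Lambda^*\R^4$ as a graded algebra \cite{HP25}. This forces $b_2^\pm(N)\leq3$.
\end{proof}

For Theorem \ref{sharp} we exploit the minus sign in Proposition \ref{res}~(c). Given a closed connected oriented 4-manifold $P$, let $L(P)\subset H^2(P;\R)$ be the span of the products of classes of degree one. Let $\ell^-(P)$ be the largest dimension of a negative definite subspace of $L(P)$. We call $P$ \emph{unbalanced} if $H_*(P;\Z)$ has no 2-torsion and $\ell^-(P)>b_2^+(P)$.

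\begin{lemma}\label{sym}
The homology of $P_g$ is torsion free, $b_2^+(P_g)=g^2-g+1$ and $\ell^-(P_g)\geq g^2-1$. In particular, $P_g$ is unbalanced for $g\geq3$.
\end{lemma}

\begin{proof}
The absence of torsion is proved by Macdonald \cite{Ma62}. If $C$ is the Riemann surface, $H^*(P_g;\R)$ is the part of $H^*(C\times C;\R)$ invariant under the exchange of the factors. Thus $H^1(P_g;\R)\cong H^1(C;\R)$, the cup product embeds $\Lambda^2H^1(P_g;\R)$ as a hyperplane in $H^2(P_g;\R)$, and $b_2(P_g)=2g^2-g+1$. Likewise $H^{2,0}(P_g)\cong\Lambda^2H^{1,0}(C)$. The Hodge index theorem gives $b_2^+(P_g)=g(g-1)+1$, so $b_2^-(P_g)=g^2$. A maximal negative definite subspace meets the hyperplane $L(P_g)$ in dimension at least $g^2-1$.
\end{proof}

\begin{proposition}\label{sums}
Let $P$, $M_0$ and $N$ be closed connected oriented $4$-manifolds, with $P$ unbalanced, and let $n\geq0$. For a suitable $k\geq1$, every nodal covering $M_0\cs(\cs_kP)\to N$ of degree at most $4$ has more than $n$ nodes.
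\end{proposition}

\begin{proof}
Put $u=b_2^+(P)$, $r=b_2(N)$ and $m=b_1(N)\,b_2(P)+1$. Let $M=M_0\cs M_1\cs\cdots\cs M_t$, where each $M_i$ with $i\geq1$ is a copy of $\cs_mP$. Suppose that for every $t\geq1$ there is a nodal covering $M\to N$ of degree at most $4$ with at most $n$ nodes. Adding disjoint copies of $N$ as trivial sheets, we make its degree $4$. Parts (a) and (b) of Proposition \ref{res}, with $2b_2^+=b_2+\sigma$ and $h_2(P)=b_2(P)$, give
\begin{equation}\label{upper}
b_2(Y)=O(t),\qquad b_2^+(Y)\leq tmu+O(1).
\end{equation}
Here and below the implied constants depend only on $P$, $M_0$, $N$ and $n$.

For $1\leq i\leq t$, let $A_i=A\cap H^1(M_i;\R)$, and let $L_i\subset L(M_i)$ be the image of $\Lambda^2A_i$. We claim that $L_i$ contains a negative definite subspace of dimension $mu+1$. Among the $m$ summands of $M_i$, choose at most $b_1(N)$ whose first cohomology groups together have the same image under $\tau$ as $H^1(M_i;\R)$. Then $A_i$ projects onto the sum of the first cohomology groups of the other summands, and so $L_i$ projects onto the sum of their spaces $L(P)$. Hence $L_i$ has codimension at most $b_1(N)\,b_2(P)=m-1$ in $L(M_i)$. As $\ell^-(M_i)\geq m(u+1)$, the claim follows.

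Next we control the transfer terms in Proposition \ref{res}~(c). Put $T_i=\tau(L_i)\subset H^2(N;\R)$, and call a pair of distinct indices $\{i,j\}$ \emph{linked} if $T_i$ and $T_j$ are not orthogonal. Products of classes in $A_i$ and $A_j$ vanish for $i\neq j$. So the subspaces $\varphi(A_i\wedge A_j)$ belonging to different pairs are mutually orthogonal, and for $a,b\in A_i$ and $c,e\in A_j$ we have
$$\varphi(a\wedge c)\cdot\varphi(b\wedge e)=-\tfrac12\,\tau(ab)\cdot\tau(ce).$$
For a linked pair, $\varphi(A_i\wedge A_j)$ therefore contains a class of non-zero square. It follows that there are at most $b_2(Y)=O(t)$ linked pairs.

Let $J$ be the set of indices $i$ such that the intersection form does not vanish on $T_i$, and put $s=|J|$. Any $r+1$ elements of $J$ include a linked pair, because $H^2(N;\R)$ cannot contain $r+1$ mutually orthogonal classes of non-zero square. If $s>r$, then $r\geq1$, and double counting gives at least $s(s-1)/(r(r+1))$ linked pairs. Thus $s=O(\sqrt t\,)$.

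Finally, let $x\in\bigoplus_{i\notin J}\Lambda^2A_i$, and let $\bar x$ be its image in $\bigoplus_{i\notin J}L_i$. Proposition \ref{res}~(c) gives
$$\varphi(x)\cdot\varphi(x)=-2\,\bar x\cdot\bar x+\tfrac12\,\tau(\bar x)\cdot\tau(\bar x).$$
Indeed, between different summands only the first transfer term survives, while within one summand all three vanish. The condition $\tau(\bar x)=0$ has codimension at most $r$. By the claim,
$$b_2^+(Y)\geq(t-s)(mu+1)-r\geq tmu+t-O(\sqrt t\,).$$
For large $t$ this contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a). Add copies of $S^4$ as trivial sheets, if necessary, to get a nodal covering $p$ of degree $4$. This affects neither $H^1$ nor $H^2$ of the total space. Since $\tau$ vanishes in degrees $1$ and $2$, Proposition \ref{res}~(c) shows that $b_2^+(Y)\geq\ell^-(P_g)$. Parts (a) and (b) of the same proposition, together with Lemma \ref{sym}, now give
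$$2(g^2-1)\leq2\,b_2^+(Y)=b_2(Y)+\sigma(Y)\leq2(g^2-g+1)+\max(n(p)-1,0).$$
For $g\geq3$ this implies $n(p)\geq2g-3$. By Lemma \ref{count}, $n(p)$ is even, so $n(p)\geq2g-2$.

(b). Apply Proposition \ref{sums} with $P=P_3$ and $M_0=\cs_5N$. The resulting manifold can be pinched onto a wedge of four or five copies of $N$. Folding the wedge onto $N$ gives $\pi_1$-surjective maps of degrees $4$ and $5$.
\end{proof}

\section{Final remarks}\label{final}

Let $f\colon M\to N$ be any map of degree $d>0$ between closed connected oriented 4-manifolds. The subgroup $f_*\pi_1(M)$ has finite index $j$, and $f$ lifts to a $\pi_1$-surjective map of degree $d/j$ to the corresponding covering space of $N$. By Theorem \ref{main}, $f$ is homotopic to a branched covering whenever $d\geq4j$.

\medskip
For non-singular coverings of $\CP^2$ by manifolds with $b_2\geq2$, the degree bounds in \cite[Theorem 1.1]{PZ21} are $5$ for odd and $6$ for even intersection forms. Both are optimal. For the first, apply Proposition \ref{sums} with $M_0=\CP^2$ and $P=P_3$. For the second, note that an even manifold maps to $\CP^2$ only with even degree. So it suffices to apply that proposition with $M_0=S^4$ and an even unbalanced $P$, which we now construct.

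Realize $P_6$ by a hyperelliptic curve $C$ with involution $\iota$. The pairs $\{x,\iota x\}$ form a sphere $S\subset P_6$. Its preimage in $C\times C$ is the graph of $\iota$, of square $-10$, so $S\cdot S=-5$. By \cite{Ma62}, $H^2(P_6;\Z)$ is generated by products of classes of degree one and by the class of the curve of pairs containing a given point. The products vanish on $S$, while that curve meets $S$ once. Hence $S^\perp$ is generated by products, which have square zero, and so it is even. The K3 surface contains a linear plumbing of four $(-2)$-spheres, with boundary $L(5,4)=-L(5,1)$ (see \cite{GS99}). Glue its exterior to the exterior of $S$ to obtain $P$. After localization at $2$ the lens space is a homology sphere, and cohomology splits along it as for a connected sum. Therefore $P$ is even, has no 2-torsion, and satisfies $b_2^+(P)=31+3<35\leq\ell^-(P)$.

\medskip
Pankka and Souto \cite{PS12} state that $T^4$ is not a branched covering of $\cs_3(S^2\times S^2)$, and deduce that Edmonds' theorem fails in dimension four. This is already incompatible with \cite[Theorem 1.3~(b)]{PZ21}. In the arXiv version of \cite{PS12}, the following step in the proof of Proposition 3.1~(2) is not justified. A deck transformation $g$ of the Galois closure $X$ is shown to fix the $r$-fold cup products of the classes in a subspace $W\subset H^1(X;\R)$, and it is inferred that $\Lambda^rg^*$ fixes $\Lambda^rW$. This inference needs the cup product to be injective on $\Lambda^rW+\Lambda^r(g^*W)$, whereas injectivity is known only on each of the two summands.

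\medskip
Theorem \ref{sharp} concerns simple coverings, and we do not know whether non-simple 4-fold coverings with embedded branch surfaces are obstructed as well. Nor do we know whether the bound $9$ given in \cite{PZ21} for $b_2(M)=1$ is optimal. Since our obstruction is built from classes of degree one, it also leaves the following open.

\begin{question}
Is every closed simply connected PL $4$-manifold a simple $4$-fold covering of $S^4$ branched over an embedded locally flat surface?
\end{question}

\end{document}
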